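\documentclass[12pt, oneside]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\vskip .3cm}

\begin{document}

\title{A non-abelian generic vanishing theorem\\
for variations of polarized Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of dimension $n$, $G$ a
connected complex reductive group with Lie algebra $\g$, and
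$\rho:\pi_1(X)\to G$ a representation whose image has reductive Zariski
closure. A dominant weight $\lambda$ determines an irreducible
representation $V_\lambda$ of $G$, and through $\rho$ a local system
$\V_\lambda$ on $X$. We regard weights as elements of $\g$ by means of an
invariant form $\la\cdot,\cdot\ra$. A sequence $\lambda_\nu$ of dominant
weights {\it has direction} $\xi$ if $|\lambda_\nu|\to\infty$ and
$\lambda_\nu/|\lambda_\nu|\to\xi$.

Fix a harmonic metric, with Higgs field $\theta$ and adjoint $\theta^*$.
The cohomology of $\V_\lambda$ is the hypercohomology of its Higgs complex
\cite{si}. Jost, Yang and Zuo \cite{jyz} studied the corresponding
description of intersection cohomology for variations of Hodge structures,
in order to pass by means of $\theta$ from geometry to topology. The first
thing one would like to learn from $\theta$ is in which degrees there is
cohomology. This is understood when $G$ is a torus and when $X$ is locally
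symmetric. Here we take up the question for general $X$ and $G$.

Let $Y$ be the compact manifold of pairs $(x,\mu)$, where $x\in X$ and $\mu$
is a Hermitian element, conjugate to $\xi$, of the fibre $\g_x$ of the
adjoint bundle. Let $\overline X$ be the conjugate complex manifold. In a
flat trivialization near $x$ the forms $\theta$ and $\theta^*$ are real
analytic, so their coefficients extend holomorphically to a neighborhood of
$(x,x)$ in $X\times\overline X$. Keeping $\mu$ constant, consider the germ
\[
C(x,\mu)=\{\la\mu,\theta\ra=0,\ \la\mu,\theta^*\ra=0\}
\subset (X\times\overline X,(x,x)).
\]
Put $\delta(\xi)=\frac12\max_Y\dim C(x,\mu)$, where an empty germ counts as
zero-dimensional.

\vskip .3cm\noindent{\bf Theorem A.} {\it Let $\bf L$ be any local system
on $X$ and let $\lambda_\nu$ have direction $\xi$. Then for all large $\nu$
\[
H^i(X,{\bf L}\otimes\V_{\lambda_\nu})=0\qquad\text{for }|i-n|>\delta(\xi).
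\]}

\noindent{\bf Remark:} If $G=\C^*$, then $\theta$ is a holomorphic $1$-form
and $\delta$ is the dimension of its zero set. This is the bound of Green
and Lazarsfeld \cite{gl}. If $X$ is locally Hermitian symmetric, $\rho$ is
the uniformizing representation and $\xi$ is regular, then $\delta(\xi)=0$.
This is, for large weights, the vanishing known from \cite{mm,vz}. Bismut,
Ma and Zhang \cite{bmz} proved acyclicity along rays of weights, on any
compact manifold, under a hypothesis which here says that
$\la\mu,\theta\ra$ has no zero on $Y$. For a variation of Hodge structures
there are always zeros, namely all $\mu$ of type $(0,0)$.

\vskip .3cm
Now let $X$ be projective and let $\rho$ be the monodromy of an integral
variation of polarized Hodge structures $\bf H$. We take for $G$ the Zariski
closure of the image of $\rho$, and assume that it is connected and
nontrivial. For an irreducible subvariety $Z\subset X$, let $G_Z$ be the
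identity component of the algebraic monodromy group of ${\bf H}|_{Z_{reg}}$,
and let $f(Z)$ be the dimension of the general fibre of the period map of
$Z$. For $(x,\mu)\in Y$ with $x\in Z_{reg}$, let $\mu_Z$ be the orthogonal
projection of $\mu$ to ${\rm Lie}\,G_Z$. Let $m_Z(\mu)$ be the number of
positive roots of $G_Z$ that vanish on $\mu_Z$. Perverse sheaves have complex
coefficients. Our main result is

\vskip .3cm\noindent{\bf Theorem B.} {\it Let $P$ be a perverse sheaf on $X$
and let $\lambda_\nu$ have direction $\xi$. If
$H^i(X,P\otimes\V_{\lambda_\nu})\neq0$ for all $\nu$, then there are an
irreducible subvariety $Z\subset X$ and a point $(x,\mu)\in Y$ with
$x\in Z_{reg}$ such that
\[
|i|\le\dim Z\qquad\text{and}\qquad |i|\le f(Z)+m_Z(\mu).
\]}

Call $Z$ {\it special} if $G_Z\ne G$, that is, if $Z$ lies in a proper
weakly special subvariety. Let $\sigma$ be the largest dimension of a special
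subvariety. We say that a statement holds {\it for generic} $\lambda$ if, for
every $\epsilon>0$, it holds for all but finitely many $\lambda$ that satisfy
$\la\lambda,\alpha\ra\ge\epsilon|\lambda|$ for all simple roots $\alpha$. It
then holds on a set of dominant weights of density one.

\vskip .3cm\noindent{\bf Theorem C.} {\it For every perverse sheaf $P$ on
$X$ and generic $\lambda$,
\[
H^i(X,P\otimes\V_\lambda)=0\qquad\text{for }|i|>\sigma .
\]
Along a sequence with arbitrary direction $\xi$, these groups eventually
vanish for $|i|>\sigma+m(\xi)$, where $m(\xi)$ is the number of positive
roots of $G$ orthogonal to $\xi$.}

\vskip .3cm\noindent{\bf Remark:} This is the counterpart, for semisimple
monodromy, of the generic vanishing theorem for perverse sheaves on abelian
varieties \cite{kw,schn,bss}. The special subvarieties cannot be left out. We
will see in \S6 that they produce cohomology outside the middle degree, even
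when $P$ is constant and the period map is finite. For general period maps,
the closest earlier result that we know is the inequality $\chi(X,P)\ge0$ of
Arapura--Wang \cite{aw} and Deng--Wang \cite{dw}. The asymptotics of
$\dim H^i/\dim V_\lambda$ are studied, for group cohomology, in \cite{gs}.
Neither gives the vanishing of an individual group.

\vskip .3cm
We give two applications. In the first, the cohomology is concentrated in a
single degree.

\vskip .3cm\noindent{\bf Theorem D.} {\it 1) Let $X$ be a compact connected
Shimura variety of neat level for the special unitary group of a central
division algebra of odd prime degree over an imaginary quadratic field
(cf.\ \cite{ko}). Then for every perverse sheaf $P$ and generic $\lambda$,
$H^i(X,P\otimes\V_\lambda)=0$ for $i\ne0$. In particular, if $X'$ is
irreducible and finite over $X$, then $IH^i(X',\V_\lambda)=0$ for
$i\neq\dim X'$ and generic $\lambda$.

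2) Suppose that the period map of $\bf H$ is finite and that
$\g=\mathfrak{sl}_2^{\,r}$, as for a compact quaternionic Shimura variety.
Let $\lambda_\nu$ have direction $(\xi_1,\dots,\xi_r)$ with $\xi_1>0$ and
$\xi_l>\xi_1+\dots+\xi_{l-1}$ for $l\ge2$. Then for every perverse sheaf $P$
and all large $\nu$, $H^i(X,P\otimes\V_{\lambda_\nu})=0$ for $i\ne0$.}

\vskip .3cm
In the second application the variation may degenerate, as it does in
\cite{jyz}.

\vskip .3cm\noindent{\bf Theorem E.} {\it Let $M$ be a smooth Zariski open
subset of an irreducible projective variety $M^*$ of dimension $n$, and let
$b=\dim(M^*\setminus M)$. Let $\bf H$ be an integral variation of polarized
Hodge structures on $M$, with quasi-finite period map and with connected,
almost $\Q$-simple monodromy group. Define $\sigma$ as above. Then for
generic $\lambda$
\[
IH^i(M^*,\V_\lambda)=0\qquad\text{for }|i-n|>\max(\sigma,b+1).
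\]}

Our lower bounds on $|\lambda|$ are not effective. For constant $P$ we do not
claim that the range in Theorem C is optimal. For noncompact Shimura
varieties, Theorem E is weaker than what automorphic methods give.

\vskip .3cm
The paper is organized as follows. In \S2 we pass to a flag bundle, following
\cite{bmz}, and recall the results from Hodge theory that we need. The
cohomology of $\V_\lambda$ is then computed by a complex which is a Witten
complex along $X$ and a Dolbeault complex along the fibres. In \S3 we show
that the Levi form of its weight has a quaternionic symmetry, so that its
eigenvalues along $X$ come in opposite pairs. We then perturb the weight to
remove the null directions, by the stratification method that
Diederich--Forn\ae ss \cite{df} and Catlin \cite{ca} used for weakly
pseudoconvex boundaries. This succeeds unless the critical set contains what
we call a null submanifold. In \S4 we deduce vanishing on each stratum of a
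perverse sheaf, and Theorem A. In \S5 we show that a null submanifold gives an
unlikely intersection on $X\times\overline X$, and we obtain Theorem B from
the Ax--Schanuel theorem. The applications and examples are in \S6. The
appendix contains the standard $L^2$-estimate used in \S4.

\section{Harmonic bundles, flag bundles and monodromy groups}

Let $K\subset G$ be a maximal compact subgroup, and let $A\mapsto A^*$ be the
conjugate-linear involution of $\g$ which is $-1$ on ${\rm Lie}\,K$. The
invariant symmetric bilinear form $\la\cdot,\cdot\ra$ is taken positive
definite on Hermitian elements. We use a $*$-stable Cartan subalgebra, so
that weights are Hermitian.

The flat $G$-bundle has a pluriharmonic reduction to $K$ \cite{co,si}, which
is real analytic. It gives metrics $h$ on all $\V_\lambda$ and an involution
$*$ on every $\g_x$. The flat connection splits as $D=\nabla+\Psi$, with
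$\nabla$ unitary and $\Psi=\theta+\theta^*$. We write vectors of
$T_\C X=TX\otimes_{\mathbb R}\C$ as $v=a+\bar b$, with $a,b$ of type $(1,0)$.
Thus $\Psi_v=\theta_a+\theta_b^*$ and $(\Psi_v)^*=\Psi_{\bar v}$. If $a,b$
have constant coefficients in holomorphic coordinates, then
\begin{equation}\label{hitchin}
\nabla_{\bar a}\theta_b=0,\qquad \nabla_a\theta_b=\nabla_b\theta_a,\qquad
[\theta_a,\theta_b]=0 .
\end{equation}

Fix a direction $\xi$. Let $G_\xi$ be its centralizer, $Q$ the standard
parabolic subgroup with Levi factor $G_\xi$, $B=G/Q$, and $N=\dim_\C B$.
Consider the flat bundle $\pi:\widetilde X\times_\rho B\to X$. Let $\eta$ be
a dominant weight with centralizer $G_\xi$. Then $B$ is the orbit of the
highest weight line in $\mathbb P(V_\eta)$. For a local holomorphic lift $e$
of $B$ to $V_\eta$, put
\[
\varphi=\log h(e,e),\qquad \la\mu,A\ra=\frac{h(Ae,e)}{h(e,e)}\quad(A\in\g_x).
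\]
The direction $\xi$ is a positive combination of such weights $\eta$, and we
define $\varphi$ and $\mu$ for $\xi$ by the same combination. The moment map
$\mu$ identifies $\widetilde X\times_\rho B$ real analytically with the
manifold $Y$ of \S1. The function $\varphi$ is defined locally, up to the
real part of a holomorphic function on $B$. On each fibre it is the potential
of a K\"ahler metric, denoted by $(\cdot,\cdot)$.

In a flat trivialization put
\[
{\cal V}=T_\C X\oplus T^{0,1}B\subset T_\C Y .
\]
This bundle is spanned by the derivatives with respect to real coordinates on
$X$ and antiholomorphic coordinates on $B$. We denote these commuting fields
by $\partial_1,\partial_2,\dots$, and their conjugates by
$\bar\partial_1,\bar\partial_2,\dots$. Call a vector bundle $\cal W$ on $Y$
{\it admissible} if it is given with local frames whose transition functions
are killed by $\cal V$. The $\partial_l$ then define a differential $d$ on the
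sections of $\Lambda^\cdot{\cal V}^*\otimes\cal W$. The same definitions apply
to $Y_U=\pi^{-1}(U)$ for a submanifold $U\subset X$.

Let $F_\lambda\subset V_\lambda$ be the space of invariants of the unipotent
radical of $Q$. It is the irreducible $G_\xi$-module of highest weight
$\lambda$. It defines an admissible subbundle
${\cal F}_\lambda\subset\pi^*\V_\lambda$, which inherits the metric $h$. For a
local system $\bf L$ on $U$ put
${\cal W}_\lambda={\cal F}_\lambda\otimes K_B\otimes\pi^*\bf L$, where $K_B$ is
the canonical bundle along the fibres.

\begin{lem}\label{coh}
The cohomology in degree $N+i$ of the complex of smooth sections of
$\Lambda^\cdot{\cal V}^*\otimes{\cal W}_\lambda$ on $Y_U$ is
$H^i(U,{\bf L}\otimes\V_\lambda)$. The inclusion into the complex of
distribution sections is a quasi-isomorphism.
\end{lem}

\pf By the Poincar\'e and Dolbeault lemmas, both complexes come from fine
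resolutions of the sheaf of sections of ${\cal W}_\lambda$ killed by $\cal V$.
By the Borel--Weil--Bott theorem and Serre duality,
$H^q(B,{\cal F}_\lambda\otimes K_B)$ is $V_\lambda$ for $q=N$ and zero
otherwise. Now apply the Leray spectral sequence of $\pi$.\qed

\begin{lem}\label{metric}
Let $\lambda$ run through a sequence with direction $\xi$, and put
$k=|\lambda|$. In suitable admissible frames of ${\cal F}_\lambda$ one has,
locally uniformly in the operator norm of $h$,
\begin{equation}\label{asy}
h^{-1}\bar\partial_mh=k\,\bar\partial_m\varphi+o(k),\qquad
\partial_l(h^{-1}\bar\partial_mh)=k\,\partial_l\bar\partial_m\varphi+o(k).
\end{equation}
\end{lem}

\pf Let $\gamma(z)$ be a local holomorphic section of $G\to B$, and write
$h_x(w,w)=|u(x)^{-1}w|^2$ with $u(x)\in G$. Decompose
$u(x)^{-1}\gamma(z)=\kappa\ell\upsilon$, with $\kappa\in K$, $\ell\in G_\xi$
and $\upsilon$ in the unipotent radical of $Q$. Then $p=\ell^*\ell$ is a
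smooth $G_\xi$-valued function, independent of $\lambda$. In the frame given
by $\gamma$, the matrix of $h$ is the action of $p$ on $F_\lambda$. Applied to
the weights $\eta$, this gives
$\bar\partial_m\varphi=\la\xi,p^{-1}\bar\partial_mp\ra$. So in each formula of
(\ref{asy}) the left side is the action of some $A\in{\rm Lie}\,G_\xi$
independent of $\lambda$, and the main term is $k\la\xi,A\ra$.

After conjugating by $\ell$ we may use the fixed norm on $F_\lambda$. By
linearity we may take $A$ Hermitian, and then move it into the Cartan
subalgebra by $K\cap G_\xi$. The weights of $F_\lambda$ lie in the convex hull
of the orbit of $\lambda$ under the Weyl group of $G_\xi$, and this group
fixes $\xi$. Hence they are all within $|\lambda-k\xi|=o(k)$ of $k\xi$.\qed

We next recall three results. In the first two, $\bf H$ is an integral
variation of polarized Hodge structures on a smooth irreducible
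quasi-projective variety $T$.

\begin{thm}\label{deligne}{\rm(\cite{de}, \S4.2; \cite{sch}, \S7)}
$G_T$ is a semisimple $\Q$-group. Its Lie algebra, and every $\Q$-simple ideal
of it, is a subvariation of ${\rm End}({\bf H})$. The Higgs field takes its
values in the complexified Lie algebra of $G_T$.
\end{thm}

The last two statements come from the theorem of the fixed part. On a finite
cover, ${\rm Lie}\,G_T$ is the annihilator of the flat tensors, and these form
constant subvariations. In the setting of Theorem B we use the Hodge metric as
the harmonic metric, so that $\theta$ takes its values in $\g^{-1,1}$.

\begin{thm}\label{cdk}{\rm(\cite{cdk}, Corollary 1.3)}
Let $t$ be a multivalued flat integral section of a variation of weight $0$
obtained from $\bf H$ by tensor operations. The set of points at which some
determination of $t$ has type $(0,0)$ is a closed algebraic subset of $T$.
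\end{thm}

If $Z$ is a component of this set, then $G_Z$ fixes a determination of $t$.
Indeed, by Baire's theorem one determination has type $(0,0)$ on an open
subset of $Z_{reg}$. All its continuations along $Z_{reg}$ then have type
$(0,0)$, and there are only finitely many integral Hodge classes of a given
norm. We will apply this to a generator $t$ of the top exterior power of a
rational subalgebra of ${\rm End}({\bf H})$. The conclusion is then that $G_Z$
normalizes a determination of the subalgebra.

\begin{thm}\label{as}{\rm({\bf Ax--Schanuel}; \cite{bcfn}, Theorem A;
\cite{bt}, Theorem 1.3)}
Let ${\cal P}\to T$ be an algebraic principal bundle under a connected
semisimple group $R$, with a regular flat connection whose monodromy is
Zariski dense in $R$. Let $W$ be an irreducible analytic germ in a horizontal
leaf, with Zariski dense projection to $T$. Then the Zariski closure of $W$ in
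$\cal P$ has dimension at least $\dim W+\dim R$.
\end{thm}

\section{The Levi form and its quaternionic symmetry}

Let $\Phi$ be a real function on an open subset of $Y$, and let
$L=v+\bar\zeta\in\cal V$, with $\zeta\in T^{1,0}B$. The {\it Levi form} of
$\Phi$ is the Hermitian form
\[
\Lev_\Phi(L)=L\bar L\Phi ,
\]
where $L$ is extended with constant coefficients in holomorphic coordinates on
$X$ and on $B$. A point is {\it critical} for $\Phi$ if the differential
$d_X\Phi$ along $X$ vanishes there. A change of holomorphic coordinates adds
to $\Lev_\Phi(a+\bar b+\bar\zeta)$ a term ${\rm Re}\,\beta(a,b)$, where
$\beta$ is a symmetric bilinear form that vanishes at critical points.

Define a conjugate-linear map $J$ of $T_\C X$, with $J^2=-1$, by
\[
J(a+\bar b)=b-\bar a .
\]
If $\Lev_\Phi$ is positive definite on $T^{0,1}B$, we define two Hermitian
forms on $T_\C X$ by
\[
\Phi^\sharp(v)=\min_\zeta\Lev_\Phi(v+\bar\zeta),\qquad
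\Phi^+(v)=\Phi^\sharp(v)+\Phi^\sharp(Jv).
\]
The term ${\rm Re}\,\beta(a,b)$ changes sign under $J$. Therefore $\Phi^+$ is
independent of the coordinates at every point, and it is compatible with
restriction to $Y_U$ for a complex submanifold $U$. If $\chi$ is a function on
$X$, then
\begin{equation}\label{chi}
(\Phi+\chi)^+(a+\bar b)=\Phi^+(a+\bar b)+2\,a\bar a\chi+2\,b\bar b\chi .
\end{equation}

\begin{lem}\label{count}
Let $\dim U=d$. If $\Phi^+$ is positive definite on a subspace of codimension
less than $2j$ in $T_\C U$, then the Levi form of $\Phi$ on $Y_U$ has at least
$N+d-j+1$ positive eigenvalues.
\end{lem}

\pf The Levi form is the orthogonal sum of its restriction to $T^{0,1}B$ and
of $\Phi^\sharp$. If the assertion fails, then $\Phi^\sharp\le0$ on a subspace
$E\subset T_\C U$ of dimension $d+j$. Thus $\Phi^+\le0$ on $E\cap JE$, which
has dimension at least $2j$. This contradicts the hypothesis.\qed

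Write $A^B$ for the holomorphic vector field on $B$ defined by $A\in\g$. We
lift $v\in T_\C X$ to $\cal V$ by
\[
L_v=v+\overline{2\Psi_{\bar v}^B}.
\]

\begin{prop}\label{levi}
One has $v\varphi=-2\la\mu,\Psi_v\ra$ and $\varphi^+=0$. The minimum defining
$\varphi^\sharp(v)$ is attained at $L_v$. If $\mu$ is regarded as a
$\g$-valued function in a flat trivialization, then $L_v\mu=0$.
\end{prop}

\pf Let $A$ be a section of the adjoint bundle over $X$, and let
$L=v+\bar\zeta$. Together with the formula for $v\varphi$, we prove
\begin{align}
L\la\mu,A\ra&=\la\mu,D_vA\ra+(A^B,\ \zeta-2\Psi^B_{\bar v}),\label{dmu}\\
\Lev_\varphi(L)&=|\zeta-2\Psi^B_{\bar v}|^2-2\la\mu,D_v\Psi_{\bar v}\ra .
\label{lphi}
\end{align}
These formulas are linear in $\xi$, so we may assume that
$\varphi=\log h(e,e)$. The section $e$ is flat along $X$, so
$\nabla_ve=-\Psi_ve$. This gives $v\varphi=-2\la\mu,\Psi_v\ra$.

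Normalize $e$ so that at the given point $h(e,e)=1$ and the derivatives of $e$
along $B$ are orthogonal to $e$. Then $A^B$ corresponds to the component
$A^\perp$ of $Ae$ orthogonal to $e$, and the metric $(\cdot,\cdot)$ corresponds
to $h$. We find $\bar\zeta\la\mu,A\ra=(A^B,\zeta)$ and
\begin{align*}
v\la\mu,A\ra&=\la\mu,\nabla_vA\ra-h(\Psi_v^\perp,(A^*)^\perp)
-h(A^\perp,\Psi_{\bar v}^\perp),\\
\la\mu,[\Psi_v,A]\ra&=h(A^\perp,\Psi_{\bar v}^\perp)
-h(\Psi_v^\perp,(A^*)^\perp).
\end{align*}
Since $D_vA=\nabla_vA+[\Psi_v,A]$, this proves (\ref{dmu}). It follows that
\begin{align*}
L(\bar v\varphi)&=-2\la\mu,D_v\Psi_{\bar v}\ra
-2(\Psi^B_{\bar v},\ \zeta-2\Psi^B_{\bar v}),\\
L(\zeta\varphi)&=\overline{\bar\zeta\,\bar v\varphi}+(\zeta,\zeta)
=(\zeta,\ \zeta-2\Psi^B_{\bar v}),
\end{align*}
and the sum of these is (\ref{lphi}).

Taking $A$ flat in (\ref{dmu}) gives $L_v\mu=0$. By (\ref{lphi}) the minimum
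is attained at $L_v$. By (\ref{hitchin}) its value for $v=a+\bar b$ is
\[
\varphi^\sharp(v)=-2\big\la\mu,\ \nabla_a\theta_b+(\nabla_a\theta_b)^*
+[\theta_a,\theta_a^*]-[\theta_b,\theta_b^*]\big\ra .
\]
Since $\nabla_a\theta_b$ is symmetric in $a$ and $b$, this changes sign under
$(a,b)\mapsto(b,-a)$. Hence $\varphi^+=0$.\qed

Consequently, for a smooth real function $\psi$ on $Y$,
\begin{equation}\label{var}
(\varphi+\epsilon\psi)^+=\epsilon\,{\cal H}_\psi+O(\epsilon^2),\qquad
{\cal H}_\psi(v):=\Lev_\psi(L_v)+\Lev_\psi(L_{Jv}),
\end{equation}
uniformly on $Y$. We want to make ${\cal H}_\psi$ as positive as possible on
the critical set. The following notion describes the obstruction.

\begin{defi}
For a locally closed real analytic submanifold $S\subset Y$ and $y\in S$, put
\[
E_y=\{v\in T_\C X\ |\ L_v,\ L_{Jv}\in T_yS\otimes\C\}.
\]
This is a $J$-stable complex subspace. For an integer $j\ge1$, we call $S$
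{\rm $j$-null} if it is nonempty and $\dim_\C E_y\ge2j$ for all $y\in S$.
\end{defi}

\begin{prop}\label{psi}
Let $\Sigma\subset Y$ be a compact subanalytic set that contains no $j$-null
submanifold. Then there is a smooth real function $\psi$ on $Y$ such that, at
every point of $\Sigma$, the form ${\cal H}_\psi$ is positive definite on a
subspace of codimension less than $2j$.
\end{prop}

\pf Call $\psi$ {\it good} at a point where it has this property. The set of
such points is open. We argue by induction on $\dim\Sigma$, starting from the
empty set. For the properties of subanalytic sets see \cite{bm}.

Choose an open subanalytic subset $S\subset\Sigma$ which is an analytic
manifold and whose complement has smaller dimension than $\Sigma$. The set
$S'=\{y\in S\ |\ \dim E_y\ge2j\}$ is subanalytic and closed in $S$. By
hypothesis it has no interior. Hence $\Sigma'=(\Sigma\setminus S)\cup S'$ is a
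compact subanalytic set of smaller dimension. By induction, some $\psi'$ is
good on an open neighborhood $\Omega$ of $\Sigma'$.

The set $\Sigma\setminus\Omega$ is compact and lies in $S\setminus S'$. By
cutting off local equations of $S$, we get finitely many smooth real functions
$g_l$ on $Y$ that vanish on $\Sigma$ and whose differentials span the conormal
space of $S$ at each point of $\Sigma\setminus\Omega$. Put $g=\sum g_l^2$. On
$\Sigma$ we have
\[
{\cal H}_g(v)=2\sum_l\big(|L_vg_l|^2+|L_{Jv}g_l|^2\big)\ge0 .
\]
So $\psi'+cg$ is good on $\Sigma\cap\Omega$ for every $c>0$. At
$y\in\Sigma\setminus\Omega$ the kernel of ${\cal H}_g$ is $E_y$, of dimension
less than $2j$. By compactness, $\psi'+cg$ is also good on
$\Sigma\setminus\Omega$ for large $c$.\qed

A null submanifold produces complex critical loci, in the following sense.

\begin{lem}\label{cx}
Let $S$ be $j$-null. Suppose that $\pi(S)$ lies in a complex submanifold
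$U\subset X$, and that $\la\mu,\theta|_U\ra=0$ at every point of $S$. After
replacing $S$ by a nonempty open subset, the following holds for every
$y=(x,\mu)\in S$. There is a connected complex submanifold
$W_y\subset U\times\overline U$ through $(x,x)$, whose tangent space there
contains $E_y$, and on which $\la\mu,\theta|_U\ra$ and $\la\mu,\theta^*|_U\ra$
vanish.
\end{lem}

\pf In a flat trivialization, $(x,\mu)\mapsto(x,x,\mu)$ embeds $S$ in
$U\times\overline U\times\g$. The image is totally real, because the diagonal
is totally real and the Hermitian elements of $\g_x$ form a real form of $\g$.
Let $S_\C$ be its local complexification. On $S$ we have
$\la\mu,\theta^*|_U\ra=\overline{\la\mu,\theta|_U\ra}=0$, so both forms vanish
on $S_\C$.

The projection $S_\C\to\g$ attains its maximal rank at some real point, so
after shrinking it has constant rank. Let $W_y$ be its fibre through $y$. For
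$v\in E_y$ the vector $L_v$ is tangent to $S_\C$, and $L_v\mu=0$ by
Proposition \ref{levi}. Thus $v$ is tangent to $W_y$.\qed

\section{$L^2$-vanishing on the strata}

Let $U$ be either $X$ or, when $X$ is projective, a smooth irreducible locally
closed subvariety. Put $d=\dim U$. We attach to $U$ a function $\chi$ and a
closed conic analytic set $\Lambda$ in the holomorphic cotangent bundle of
$X$. If $U$ is closed, then $\chi=0$ and $\Lambda$ is the conormal bundle of
$U$.

Otherwise, let $U^c$ be the closure of $U$. Choose sections $u_l$ of an ample
Hermitian line bundle on $X$ with common zero set $U^c\setminus U$, and put
$\chi=\log\sum|u_l|^2$. Then $\sqrt{-1}\partial\bar\partial\chi$ is bounded
below by a negative multiple of the K\"ahler form. Choose a log resolution
$\tau:\widehat U\to U^c$ of the ideal $(u_l)$ which is an isomorphism over
$U$. Locally
\begin{equation}\label{log}
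\tau^*\chi=\sum_lm_l\log|z_l|^2+(\text{a smooth function}),\qquad m_l\ge1,
\end{equation}
where the $z_l$ define the components of the normal crossing divisor
$\widehat U\setminus U$. This divisor stratifies $\widehat U$. Let $\Lambda$ be
the set of covectors $\omega\in T^*_xX$ such that, for some
$\hat x\in\tau^{-1}(x)$, the covector $\tau^*\omega$ annihilates the tangent
space to the stratum through $\hat x$. Since $\tau$ is proper, $\Lambda$ is
closed and algebraic. We will use three properties.

\vskip .2cm
(a) $|d(\chi|_U)|\to\infty$ at the boundary of $U$, in the metric induced from
$X$.

(b) Let covectors $\omega_l$ at points of $U$ converge to $\omega$, and suppose
that $\omega_l|_U=s_l\,\partial(\chi|_U)$ with $s_l\to0$. Then
$\omega\in\Lambda$.

(c) If $X$ is projective, every irreducible subvariety $Z$ has a dense Zariski
open smooth subset over which $\Lambda$ annihilates $TZ$.
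\vskip .2cm

\noindent Property (a) follows from (\ref{log}), because $d\tau$ is bounded.
Property (b) also follows from (\ref{log}): lift the points to $\widehat U$,
pass to a convergent subsequence, and note that $\partial\chi$ is bounded on
holomorphic vector fields tangent to the divisor. For (c), cut the
intersections of $\tau^{-1}(Z)$ with the strata into smooth pieces. By generic
smoothness these pieces are submersive over a dense open subset of $Z$.

Define the compact real analytic set
\[
\Sigma_U=\{(x,\mu)\in Y\ |\ \la\mu,\theta\ra\in\Lambda\}.
\]

\begin{thm}\label{strata}
Suppose that $\Sigma_U$ contains no $j$-null submanifold. Let $\bf L$ be a
local system on $U$ and let $\lambda_\nu$ have direction $\xi$. Then
$H^i(U,{\bf L}\otimes\V_{\lambda_\nu})=0$ for $i\le d-j$ and all large $\nu$.
\end{thm}

\pf Take $\psi$ from Proposition \ref{psi}. There are a neighborhood $\Omega$
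of $\Sigma_U$ and a constant $c_0>0$ such that, at each point of $\Omega$, one
has ${\cal H}_\psi\ge c_0$ on a subspace of codimension less than $2j$. On
$Y_U$ consider the weight
\[
\Phi=\varphi+\epsilon\psi+s\chi,\qquad \epsilon,s>0 .
\]
The $(1,0)$-part of $d_X\varphi$ is $-2\la\mu,\theta\ra$. By (b) and the
compactness of $Y$, all critical points of $\Phi$ on $Y_U$ therefore lie in
$\Omega$ when $\epsilon$ and $s$ are small. By (\ref{chi}) and (\ref{var}),
\[
\Phi^+\ge\epsilon\,{\cal H}_\psi-C\epsilon^2-Cs\qquad\text{on }T_\C U
\]
for some constant $C$. Fix $\epsilon$ small, and then $s$ much smaller. By
Lemma \ref{count}, the Levi form of $\Phi$ has at least $N+d-j+1$ positive
eigenvalues at every critical point.

Choose metrics on $K_B$ and $\bf L$, put $k=|\lambda|$, and multiply the
resulting metric of ${\cal W}_\lambda$ by $e^{k(\epsilon\psi+s\chi)}$. By Lemma
\ref{metric}, the new metric satisfies (\ref{asy}) with $\Phi$ in place of
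$\varphi$. If $U$ is closed, the theorem now follows from Proposition
\ref{est} of the appendix and Lemma \ref{coh}.

If $U$ is not closed, we first modify the metric at infinity. By (a) there is
a $c$ such that $s|d(\chi|_U)|>2|d_X(\varphi+\epsilon\psi)|$ over
$\{\chi\le-c\}$. The flow of $-{\rm grad}\,\chi/|{\rm grad}\,\chi|^2$ on $U$
identifies this set with a cylinder $\{\chi=-c\}\times[0,\infty)$. The base is
compact, and the second coordinate is $t=-\chi-c$. Flat transport in $t$ makes
$Y_U$ and ${\cal W}_\lambda$ into products over the cylinder. Choose a smooth
function $\kappa(t)$ which equals $t$ near $0$, is constant for $t\ge1$, and
satisfies $0\le\kappa'\le1$. Replace the values at $t$ of $h$, $\varphi$,
$\psi$ and the metrics of $K_B$ and $\bf L$ by their values at $\kappa(t)$,
and leave $\chi$ unchanged. Then (\ref{asy}) still holds. On the cylinder
$\partial\Phi/\partial t\le-s/2$, so there are no critical points on it.

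For $t\ge1$ the metric of ${\cal W}_\lambda$ is now $e^{-kst}$ times a product
metric. The map $t\mapsto\kappa(t)$ acts as the identity on cohomology. Hence
every class has a smooth representative that is independent of $t$ for
$t\ge1$, and this representative is square integrable. In degrees at most
$N+d-j$, Proposition \ref{est} shows that it is the differential of an
$L^2$-form when $\nu$ is large. By Lemma \ref{coh} the class is zero.\qed

The highest weights of the dual representations $V_{\lambda_\nu}^*$ also have
a direction, which is conjugate to $-\xi$. Passing to this sequence replaces
$(x,\mu)$ by $(x,-\mu)$, and changes neither $C(x,\mu)$ nor $m_Z(\mu)$. By
Poincar\'e and Verdier duality, it thus suffices to treat $i<n$ in Theorem A
and $i\le0$ in Theorem B.

\vskip .3cm\noindent{\bf The proof of Theorem A:} Let $j\ge1$, and suppose
that $H^{n-j}(X,{\bf L}\otimes\V_{\lambda_\nu})\ne0$ for infinitely many $\nu$.
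By Theorem \ref{strata}, the set $\Sigma_X=\{\la\mu,\theta\ra=0\}$ contains a
$j$-null submanifold. By Lemma \ref{cx}, some $C(x,\mu)$ contains a manifold
$W_y$ of dimension at least $2j$. Hence $j\le\delta(\xi)$.\qed

Now let $X$ be projective. If $S\subset Y$ is a connected real analytic
submanifold, then the Zariski closure $Z$ of $\pi(S)$ is irreducible, and it
does not change when $S$ is replaced by a nonempty open subset. We call $S$
{\it critical} if $\pi(S)\subset Z_{reg}$ and $\la\mu,\theta|_Z\ra=0$ on $S$.

\begin{cor}\label{perv}
Let $P$ be perverse and $j\ge1$. If
$H^{-j}(X,P\otimes\V_{\lambda_\nu})\neq0$ for all $\nu$, then $Y$ contains a
critical $j$-null submanifold.
\end{cor}

\pf Choose an algebraic Whitney stratification adapted to $P$. For the
inclusion $\iota$ of a stratum $U$, the sheaves ${\cal H}^q(\iota^!P)$ are
local systems, and they vanish for $q<-\dim U$. By the exact sequences of local
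cohomology, $H^{-j}(X,P\otimes\V_\lambda)$ is filtered by subquotients of the
groups $H^{-j-q}(U,{\cal H}^q(\iota^!P)\otimes\V_\lambda)$. Here
$-j-q\le\dim U-j$. By Theorem \ref{strata}, some $\Sigma_U$ contains a $j$-null
submanifold. By (c), a connected open subset of it is critical.\qed

\section{Null submanifolds and special subvarieties}

This section is devoted to Theorem B. We begin with a lemma on adjoint orbits.

\begin{lem}\label{orbit}
Let $\h$ be a complex semisimple Lie algebra of rank $l$, and let
$\mathfrak b\subset\h$ be a linear subspace containing a Cartan subalgebra.
Then every adjoint orbit meets $\mathfrak b$ in dimension at most
$\dim\mathfrak b-l$.
\end{lem}

\pf The basic homogeneous invariants define a map $\mathfrak b\to\C^l$ which
is constant on orbits. Its fibre over $0$ is a cone of nilpotent elements.
This cone meets the Cartan subalgebra only in $0$, so it has dimension at most
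$\dim\mathfrak b-l$. By homogeneity and the semicontinuity of fibre dimension,
the same bound holds for all fibres.\qed

\noindent{\bf The proof of Theorem B:} For $i=0$ we may take $Z$ to be a
point. So let $i=-j<0$. By Corollary \ref{perv} there are critical $j$-null
submanifolds. Choose one, $S$, for which the Zariski closure $Z$ of $\pi(S)$
has the least possible dimension $d$. Every connected nonempty open subset of
$S$ has the same property, so we may shrink $S$ freely.

Let $Z'$ be a connected finite \'etale cover of a projective resolution of
$Z$, on which the algebraic monodromy group is the connected group $H=G_Z$.
Let $\h$ be its Lie algebra over $\Q$. By Theorem \ref{deligne}, $\theta|_Z$
takes its values in $\h_\C$. Let $r=d-f(Z)$ be its generic rank. We may assume
that $\pi(S)$ lies in a small ball $\Delta\subset Z_{reg}$ which lifts
isomorphically to $Z'$ and on which $\theta|_Z$ has rank $r$. We may also
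assume that $\dim E_y$ is constant, and that the conclusion of Lemma \ref{cx}
holds with $U=\Delta$. We trivialize the local system over $\Delta$.

Let $E'_y\subset T^{1,0}Z$ be the projection of $E_y$. If $a+\bar b\in E_y$,
then $b-\bar a\in E_y$. Thus the projection of $E_y$ to $T^{0,1}Z$ is
$\overline{E'_y}$. The space $d\pi(T_yS\otimes\C)$ contains $E_y$ and is stable
under conjugation. So it contains both $a+\bar b$ and $\bar b-a$. Therefore
\begin{equation}\label{split}
E_y\subset E'_y\oplus\overline{E'_y}\subset d\pi(T_yS\otimes\C).
\end{equation}
In particular $j\le\dim E'_y\le d$, which is the first inequality of the
theorem. If $\h=0$, then $f(Z)=d$ and the proof is complete. We assume from
now on that $\h\ne0$.

\vskip .2cm\noindent{\bf Step 1:} {\it Let $\s$ be a $\Q$-simple ideal of
$\h$, and let $\theta^\s$ be the corresponding component of $\theta|_Z$. Then
there is no nonempty open subset of $S$ on which $\theta^\s(E'_y)=0$
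identically.}

Suppose that there is one. Compose $\pi$ with the local period map of the
variation $\s$, and shrink the subset so that this real analytic map has
constant rank. By (\ref{split}), its differential kills $L_v$ for every
$v\in E_y$. Hence a connected fibre $S'$ of this map is again $j$-null.

The period map of $\s$ on $Z'$ is not constant, because its integral monodromy
is infinite. Its fibres are therefore proper closed analytic subsets of $Z'$,
and they are algebraic by Chow's theorem. So the Zariski closure of $\pi(S')$
is a proper subvariety of $Z$. An open subset of $S'$ lies over the smooth
locus of this subvariety, and it is critical. This contradicts the minimality
of $d$.

\vskip .2cm
The conjugate variety $\overline{Z'}$ is projective. On it, the same local
system with the conjugate Hodge filtration $\overline F$ is an integral
variation, with Higgs field $\theta^*$. So $Z'\times\overline{Z'}$ carries a
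variation with monodromy group $H\times H$. For $y\in S$, let $T_y$ be the
Zariski closure of $W_y$ in $Z'\times\overline{Z'}$. Let
$\m_y\subset\h\oplus\h$ be the Lie algebra of the monodromy group of
$(T_y)_{reg}$, with base point in the connected set $W_y\cap(T_y)_{reg}$.

\vskip .2cm\noindent{\bf Step 2:} {\it There is a $y\in S$ with
$\m_y=\h\oplus\h$.}

Apply Theorem \ref{deligne} to $(T_y)_{reg}$, and let the base point tend to
$(x,x)$ in $W_y$, where $x=\pi(y)$. We find that $\m=\m_y$ has the following
two properties.

\vskip .2cm
(i) $\m$ is a sub-Hodge structure of $(\h,F_x)\oplus(\h,\overline F_x)$.

(ii) $(\theta_a,\theta_b^*)\in\m_\C$ for all $a+\bar b\in E_y$.
\vskip .2cm

\noindent There are only countably many rational subalgebras. By Baire's
theorem we may shrink $S$ so that $\m_y$ equals a fixed $\m$ for a dense set of
$y$. Conditions (i) and (ii) are closed, so they hold for this $\m$ at every
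point of $S$.

Let $\m_1,\m_2\subset\h$ be the two projections of $\m$. By (i), they are
sub-Hodge structures of $\h$ at all points of $\pi(S)$, and $\pi(S)$ is
Zariski dense in $Z'$. By Theorem \ref{cdk} and the remark after it, $H$
normalizes them. So they are ideals. By (ii) and Step 1, each has a nonzero
component in every simple ideal of $\h$. Hence $\m_1=\m_2=\h$.

Suppose that $\m\ne\h\oplus\h$. By Goursat's lemma there are $\Q$-simple
ideals $\s_1,\s_2$ such that the image of $\m$ in $\s_1\oplus\s_2$ is the graph
of an isomorphism $\phi$. By (i),
\[
\phi(F^\cdot_x\s_1)=\overline F{}^\cdot_x\s_2\qquad\text{for all }x\in\pi(S).
\]
The left side is holomorphic in $x$ and the right side is antiholomorphic. By
(\ref{split}) we may differentiate this identity along any $a\in E'_y$. This
gives $\theta^{\s_1}(E'_y)=0$ on $S$, contrary to Step 1.

\vskip .2cm\noindent{\bf Step 3:} {\it If $y=(x_0,\mu)$ is as in Step 2, then
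$j\le f(Z)+m_Z(\mu)$.}

The algebra $\h_\C$ is $*$-stable at $x_0$. So $\mu_Z$ is Hermitian, and in
particular semisimple. Its centralizer in $H$ has dimension $l+2m$, where $l$
is the rank of $H$ and $m=m_Z(\mu)$.

Let $\cal P$ be the flat principal $H\times H$-bundle on
$Z'\times\overline{Z'}$. Its points are quadruples $(x,x',u,u')$, where the
frames $u$ and $u'$ identify the fibres of the adjoint bundle at $x$ and $x'$
with the fixed algebra $\h_\C$. By GAGA, $\cal P$, the Hodge filtrations and
the Kodaira--Spencer maps are algebraic. Let ${\cal P}^\circ$ be the Zariski
open set on which the period maps have rank $r$ at $x$ and at $x'$, and on
which the filtrations $uF_x$ and $u'\overline F_{x'}$ are opposed. Every point
of ${\cal P}^\circ$ defines a grading of the Lie algebra $\h_\C$ by
\[
\h^p=uF^p_x\cap u'\overline F{}^{-p}_{x'} .
\]
The images of the two Kodaira--Spencer maps, in ${\rm Gr}_F^{-1}$ and
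${\rm Gr}_{\overline F}^{-1}$, become $r$-dimensional subspaces
$\mathfrak a\subset\h^{-1}$ and $\mathfrak a'\subset\h^{1}$. Define the
algebraic set
\[
{\cal C}=\{\mu_Z\in(\mathfrak a\oplus\mathfrak a')^\perp\}
\subset{\cal P}^\circ .
\]

The flat trivialization lifts $\Delta\times\overline\Delta$ to a horizontal
leaf. On this leaf, near the diagonal, the two Kodaira--Spencer maps with
values in $\h^{-1}$ and $\h^1$ are holomorphic in $(x,x')$. On the diagonal
they equal $\theta|_Z$ and $\theta^*|_Z$. So they are the holomorphic
extensions of these forms, and the lift of the germ $W_y$ lies in $\cal C$. By
Step 2 we can apply Theorem \ref{as} over $(T_y)_{reg}$. It gives
\begin{equation}\label{lower}
\dim{\cal C}\ge\dim W_y+2\dim H\ge2j+2\dim H .
\end{equation}

For an upper bound, let $H$ act diagonally on the two frames. This action on
${\cal P}^\circ$ is free, and it moves
$\mathfrak b=(\mathfrak a\oplus\mathfrak a')^\perp$ by the adjoint action. The
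space $\mathfrak b$ has dimension $\dim H-2r$. It contains $\h^0$, and hence a
Cartan subalgebra. By Lemma \ref{orbit}, the set of $g\in H$ with
${\rm Ad}(g^{-1})\mu_Z\in\mathfrak b$ has dimension at most
\[
(l+2m)+(\dim H-2r-l)=\dim H-2r+2m .
\]
Thus $\cal C$ has codimension at least $2r-2m$ in every orbit, and
\begin{equation}\label{upper}
\dim{\cal C}\le2d+2\dim H-2r+2m .
\end{equation}
From (\ref{lower}) and (\ref{upper}) we get $j\le d-r+m=f(Z)+m_Z(\mu)$.\qed

\section{Applications and examples}

\noindent{\bf The proof of Theorem C:} Suppose that the cohomology in degree
$i$ is nonzero along a sequence with direction $\xi$, and take $Z$ and $\mu$
from Theorem B. If $Z$ is special, then $|i|\le\dim Z\le\sigma$. Otherwise
$G_Z=G$ and $m_Z(\mu)=m(\xi)$. The components of the fibres of the period map
have finite monodromy, so they are special, and $f(Z)\le\sigma$. In both cases
$|i|\le\sigma+m(\xi)$. Finally, any infinite set of weights satisfying
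$\la\lambda,\alpha\ra\ge\epsilon|\lambda|$ for all simple $\alpha$ contains a
sequence whose direction has $m(\xi)=0$.\qed

\noindent{\bf The proof of Theorem D:} 1) Let $A$ be the division algebra,
$F$ its center, and $p$ its degree. The family of abelian varieties over $X$
has monodromy group $G=SU(A)$ and finite period map. If $\dim Z>0$, then $G_Z$
is thus a nontrivial semisimple $\Q$-subgroup of $G$. We recall why it must be
all of $G$.

Since $p$ is prime, every $F$-subalgebra of $A$ other than $F$ and $A$ is a
field of degree $p$ over $F$. So $G_Z(\Q)$ spans $A$, and the standard
representation of $SL_p$ is irreducible under $G_Z$. A maximal $\Q$-torus of
$G_Z$ spans a field of degree $p$. Hence its $p$ weights are Galois conjugate
and have the same length, so the representation is minuscule. The only
faithful minuscule representations of odd prime dimension $p$ are the standard
representation of $SL_p$ and its dual. Thus $G_Z=G$.

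So $\sigma=0$ and Theorem C applies. The last assertion follows because finite
direct images preserve perversity.

2) Here $f(Z)=0$ for all $Z$, so by Theorem B it is enough to show that
$m_Z(\mu)=0$. A simple factor of the complex Lie algebra of $G_Z$ is a copy of
$\mathfrak{sl}_2$. It projects isomorphically, and compatibly with $*$, onto
the factors of $\g$ in a nonempty set $I$, and trivially to the others.
Identify its Hermitian elements with Euclidean $\mathbb R^3$. The component of
$\mu_Z$ in this factor is a positive multiple of $\sum_{l\in I}\mu_l$, where
$|\mu_l|=\xi_l$. The longest term is longer than the sum of the others, so
this component is not zero. Thus $\mu_Z$ is regular.\qed

\noindent{\bf The proof of Theorem E:} Let $Z\subset M$ be special and of
positive dimension. Then ${\rm Lie}\,G_Z$ is a nonzero proper rational
subalgebra of $\g$, so it is not an ideal. By Theorems \ref{deligne} and
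\ref{cdk}, $Z$ lies in a component of the Hodge locus of this subalgebra, and
that component is special. These components form a countable collection of
subvarieties of dimension at most $\sigma$.

Put $c=\max(\sigma,b+1)$. We may assume that $c<n$. Let $X$ be a very general
linear section of $M^*$ of codimension $c$. It is smooth and irreducible, it
lies in $M$, and it meets each member of the collection in a finite set. By
the Lefschetz theorem (\cite{gm}, Part II, 1.2), the pair $(M,X)$ is
$(n-c)$-connected. So $X$ has monodromy group $G$, and it has no special
subvariety of positive dimension. For $i<n-c$ we have
\[
IH^i(M^*,\V_\lambda)=H^i(M,\V_\lambda)=H^i(X,\V_\lambda),
\]
the first equality because the boundary has codimension $n-b>n-c$. By Theorem
C the last group vanishes for generic $\lambda$. The degrees $i>n+c$ follow by
duality.\qed

\noindent{\bf Remarks.} 1) The bound $|i|\le\dim Z$ in Theorem B is attained.
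Suppose that $\xi$ is proportional to a weight $\eta$, and that $\mu_Z=0$ for
some $(x,\mu)\in Y$ over $Z_{reg}$. Then the moment map for $G_Z$ on $B$ has a
zero. Hence $V_{k\eta}^{G_Z}\ne0$ for infinitely many $k$ (\cite{mfk},
Chapter 8). Let $P$ be the direct image of the intersection complex of a finite
cover of $Z$ with connected monodromy group. Then
$H^{-\dim Z}(X,P\otimes\V_{k\eta})=V_{k\eta}^{G_Z}$.

2) For constant coefficients, a finite Albanese map is enough for generic
vanishing, but a finite period map is not. Let $T$ be a projective manifold of
dimension $t$, carrying a variation with finite period map and connected
monodromy group. Let $3\le n\le t+1$. Blow up the diagonal of $T\times T$, and
let $X$ be the intersection of $2t-n$ general hypersurfaces of high degree in
the blow-up. Containing a given curve imposes more than $t$ conditions on such
a hypersurface. So each of them lowers the dimension of all
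positive-dimensional fibres over $T\times T$. Since $2t-n\ge t-1$, the map
$X\to T\times T$ is finite. By the Lefschetz theorem and the blow-up formula,
$X$ has the same monodromy group as $T\times T$, and
\[
H^2(X,\V_\lambda\boxtimes\V_\lambda^*)\supset
H^0(T,\V_\lambda\otimes\V_\lambda^*)\ne0
\]
for every $\lambda$, although $2<n$. This class is carried by the special
divisor that lies over the diagonal.

\vskip 1cm\noindent{\bf APPENDIX:} We prove the estimate used in \S4. It
combines the argument of Andreotti--Vesentini \cite{av} and H\"ormander
\cite{ho} with Witten's localization at critical points \cite{wi}.

Let $U$ be a manifold which is compact outside a cylindrical end, possibly
empty, with coordinate $t$. Let $Y_U\to U$ be a flat bundle with compact
complex fibre $B$. Let ${\cal W}_k$ be admissible Hermitian bundles on $Y_U$,
indexed by a sequence of real numbers $k\to\infty$. We assume that (\ref{asy})
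holds with a weight $\Phi$, defined up to real parts of holomorphic functions
on $B$. Far out on the end, we assume that the bundles are products, that the
metrics are $e^{-kst}$ times product metrics, and that
$\partial\Phi/\partial t=-s\ne0$. The metric on $\cal V$ and the volume form
are taken to be products there. The space of $L^2$-forms does not depend on
their choice.

\begin{prop}\label{est}
Suppose that $\Lev_\Phi$ has at least $q+1$ positive eigenvalues at every
critical point. Then for large $k$, every $d$-closed $L^2$-section of
$\Lambda^q{\cal V}^*\otimes{\cal W}_k$ is the differential of an
$L^2$-section.
\end{prop}

\pf Let $r$ be the rank of $\cal V$. The critical set is compact. Using a
connection on $U$, extend the Levi form from it to a smooth Hermitian form on
$\cal V$, and represent this form by an endomorphism $R$ for some metric. Let
$c>0$ be a lower bound on the critical set for the $q+1$ largest eigenvalues.
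Choose a smooth positive function $w$ on $\mathbb R$, equal to $1$ on
$(-\infty,0]$ and to a very small constant on $[c,\infty)$. Near the critical
set, multiply the metric by $w(R)$. The $q+1$ largest eigenvalues become very
large, and the negative ones do not change. So we may assume that at every
critical point the sum of any $r-q$ eigenvalues is positive.

Put ${\cal Q}(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2$. We claim that there is a
$c_1>0$ such that
\begin{equation}\label{apriori}
{\cal Q}(\alpha)\ge c_1k\|\alpha\|^2
\end{equation}
for all large $k$ and all smooth compactly supported $\alpha$ of degree $q$.

First let $\alpha$ be supported in a small chart, with an orthonormal frame
$e_1,\dots,e_r$ of $\cal V$. Let $D_l$ be differentiation of the coefficients
along $e_l$, and let $\varepsilon_l$ and $\iota_l$ be the exterior and interior
products. Then $d=\sum\varepsilon_lD_l+O(1)$ and
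$d^*=\sum\iota_lD_l^*+O(1)$, with bounds independent of $k$. From
$\iota_m\varepsilon_l+\varepsilon_l\iota_m=\delta_{lm}$ we get
\[
\Big\|\sum\varepsilon_lD_l\alpha\Big\|^2+\Big\|\sum\iota_lD_l^*\alpha\Big\|^2
=\sum\|D_l^*\alpha\|^2
+\sum\big(\iota_m\varepsilon_l[D_m^*,D_l]\alpha,\alpha\big).
\]
For the coordinate fields,
$\partial_m^*=-\bar\partial_m-h^{-1}\bar\partial_mh+O(1)$. So (\ref{asy}) gives
$[\partial_m^*,\partial_l]=k\,\partial_l\bar\partial_m\Phi+o(k)$. Hence
$[D_m^*,D_l]$ equals $k\Lev_\Phi(e_l,e_m)+o(k)$, plus a combination of the
$D_i$ and $D_i^*$ whose coefficients do not depend on $k$. After an integration
by parts, this combination contributes
$O(\sum\|D_i^*\alpha\|\,\|\alpha\|+\|\alpha\|^2)$. Therefore
\begin{equation}\label{bochner}
2{\cal Q}(\alpha)\ge\tfrac12\sum\|D_l^*\alpha\|^2
+k\sum\big(\Lev_\Phi(e_l,e_m)\,\iota_m\varepsilon_l\alpha,\alpha\big)
-o(k)\|\alpha\|^2 .
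\end{equation}

In degree $q$, the eigenvalues of
$\sum\Lev_\Phi(e_l,e_m)\iota_m\varepsilon_l$ are sums of $r-q$ eigenvalues of
$\Lev_\Phi$. This proves (\ref{apriori}) near a critical point. Near any other
point there is a real coordinate field $\partial_m$ for which
$|\partial_m\Phi|$ has a positive lower bound. We have
$\partial_m+\partial_m^*=-k\,\partial_m\Phi+o(k)$ and
$\|\partial_m\alpha\|^2=\|\partial_m^*\alpha\|^2+O(k)\|\alpha\|^2$. So the first
term on the right of (\ref{bochner}) is at least a positive multiple of
$k^2\|\alpha\|^2$, and (\ref{apriori}) holds again.

Cover $Y_U$ by such charts, with a partition of unity $\sum\beta_i^2=1$, both
periodic in $t$ far out on the end. The constants are then uniform, and
$\sum{\cal Q}(\beta_i\alpha)\le2{\cal Q}(\alpha)+O(1)\|\alpha\|^2$. This proves
(\ref{apriori}) in general.

By cutting off in $t$ and by Friedrichs' lemma, (\ref{apriori}) extends to all
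$\alpha\in L^2$ with $d\alpha,d^*\alpha\in L^2$. By the Hilbert space lemma of
\cite{ho}, \S1.1, the kernel of $d$ in degree $q$ then equals the image of
$d$.\qed

\end{document}
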